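\documentclass[10pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage[round]{natbib}

\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{rmk}{Remark}
\newtheorem{thm}{Theorem}
\newtheorem{exm}{Example}
\newtheorem{dfn}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\vol}{vol}

\title{\bf Post-hoc Choice of the $e$-value:\\ a Finite-sample Wilks Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A post-hoc $p$-value lets us choose the significance level after seeing the data, but the analysis must still be fixed in advance.
We determine what it costs to choose the analysis post-hoc as well.
Suppose that each of $n$ independent observations provides a convex family of $e$-values with a common parameter in $\R^d$, and let $M$ be the product $e$-value that is largest in hindsight.
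Examples are the likelihood ratio statistic of any model whose densities are affine in the parameter, and the empirical likelihood ratio for $d$ moment constraints on a given sample space.
We prove that $\E M^h \leq (1-h)^{-d}$ for every $0<h<1$ and every $n$, without regularity conditions.
In other words, the moment generating function of $2\log M$ is at most that of a $\chi^2$ distribution with $2d$ degrees of freedom.
This removes the customary penalty of order $d\log n$.
For affine families, we also show that the worst case of $\E M^h$ has the exact order $(1-h)^{-d/2}$ as $h \to 1$, which gives a sharp integral test for turning $M$ into a post-hoc $p$-value.
Finally, we obtain sequential tests with the optimal $\log\log n$ boundary, and the optimal $d/n$ rate for maximum likelihood in every convex model.
\end{abstract}

\noindent{\it Keywords:} $e$-values, post-hoc $p$-values, $p$-hacking, likelihood ratio, empirical likelihood, universal portfolios.

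\section{Introduction}
An analyst who has seen the data is tempted to adjust two things: the level and the analysis.
\citet{koning2023} shows how to permit the first.
A $p$-value remains valid in expectation at every data-dependent level precisely when its reciprocal is an $e$-value; see also \citet{grunwald2024}.

The second adjustment, $p$-hacking, is the one that buys power.
A good $e$-value must be tuned to the alternative, which we do not know.
Given a family of $e$-values with a parameter $\lambda \in \R^d$, we would like to report the largest one, $M$.
This is also the statistic that classical theory recommends, since it is a maximized likelihood ratio.
But $M$ is not an $e$-value, and each of the general remedies has a drawback:
\begin{itemize}
	\item \textbf{Asymptotics}. We may compare $2\log M$ to a $\chi^2_d$ distribution \citep{wilks1938, owen1990}. This needs regularity conditions and gives no guarantee at the sample size we have.
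	\item \textbf{Mixing}. We may average over $\lambda$ \citep{cover1991, cover1996}. This gives an $e$-value, but its logarithm may fall short of $\log M$ by an amount of order $d \log n$.
	\item \textbf{Splitting}. We may choose $\lambda$ on one part of the data and evaluate it on the rest \citep{wasserman2020}. This is valid, but it replaces $M$ by a different statistic.
\end{itemize}
The penalty $d\log n$ grows with the sample size, while the asymptotic penalty does not.
This raises a basic question: is that growth the price of a finite-sample guarantee?

We show that it is not.
For independent observations and any convex family of dimension $d$,
\begin{align}\label{eq:intro}
	\E M^h \leq (1-h)^{-d}, \quad \textnormal{for all } 0<h<1 \textnormal{ and all } n.
\end{align}
The observations need not be identically distributed, the $e$-values need not be bounded or have a variance, and the truth may lie on the boundary of the parameter set.
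Under the conditions of Wilks's theorem, the limit distribution of $M$ has $h$-th moment $(1-h)^{-d/2}$.
So dropping all of these conditions, and the limit, at most doubles the degrees of freedom.

It follows that $(1-h)^{-d}M^{-h}$ is a post-hoc $p$-value.
With it, the level and the analysis may both be chosen after seeing the data.
It also follows that
\begin{align*}
	\log M < d + \sqrt{2d\log(1/\alpha)} + \log(1/\alpha)
\end{align*}
with probability at least $1-\alpha$, which gives finite-sample likelihood ratio tests and confidence regions.

We then determine the exact price when the evidence is strong.
For affine families, the worst case of $\E M^h$ is within a factor $C_d$ of the Wilks value $(1-h)^{-d/2}$.
As a result, a post-hoc $p$-value need only exceed $1/M$ by a factor slightly larger than $(\log M)^{d/2}$, and no smaller factor works in general.

Section \ref{sec:setting} describes the setting.
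Section \ref{sec:main} proves \eqref{eq:intro}, and Section \ref{sec:price} covers the exact price.
Section \ref{sec:beyond} applies \eqref{eq:intro} to sequential testing and to estimation.

\subsection{Contributions to the literature}
Two special cases of \eqref{eq:intro} are known, and they are the closest earlier results.
\citet{agrawal2020} proves it for i.i.d.\ multinomial data through a combinatorial identity, which is refined by \citet{guo2021}.
\citet{ming2026} treat the one-dimensional family $1-\lambda+\lambda E_i$, $\lambda \in [0,1]$, and prove $\Prob(M \geq 1/\alpha) \leq \alpha$, settling a conjecture of \citet{wang2003}.
For that family, their tail bound is sharper than the one we obtain from \eqref{eq:intro}.

For general families with $d>1$, the assumption-free bounds that we know come from the regret of universal portfolios and grow with $\log n$ \citep{cover1996, ordentlich1998, agrawal2021}.
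Finite-sample versions of Wilks's theorem such as that of \citet{spokoiny2012} require moment and smoothness conditions.

We make three contributions.
First, we prove \eqref{eq:intro} for every convex family in every dimension.
This also shows that the $h$-valid $e$-values with $h<1$ of \citet{koning2023} include the maximized likelihood ratio, up to a constant that is free of $n$.
Second, we find the exact order of the worst case as $h \to 1$.
Third, we remove the $\log n$ terms from sequential tests of moment constraints and from the risk of maximum likelihood in convex models.

Our proofs use several existing ideas.
Shrinking the parameter set toward its best point is the argument of \citet{blum1999} for universal portfolios.
Leave-one-out bounds for the logarithmic loss appear in \citet{forster2002}.
Averaging a Bayes factor over training samples is due to \citet{berger1996}, and its validity for a fixed split follows as in \citet{wasserman2020}.
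The new step is to apply a leave-one-out inequality to random subsamples of every size, and to integrate the result into a pathwise bound on $M$.
In the appendix, we count convex sets by pairing them with their polars, an idea from the approximation of convex bodies \citep{arya2024}.

\section{Testing with a pre-specified $e$-value}\label{sec:setting}
\subsection{The problem}
We observe independent variables $X_1, \dots, X_n$, which may have different distributions.
Throughout, $\Prob$ and $\E$ refer to an arbitrary distribution in the hypothesis, so that all results cover composite hypotheses.

An $e$-value is a non-negative statistic with expectation at most 1.
A statistic $p$ is a post-hoc $p$-value if $\E[\mathbb{I}\{p \leq \widetilde{\alpha}\}/\widetilde{\alpha}] \leq 1$ for every data-dependent level $\widetilde{\alpha}$.
This is equivalent to $\E[1/p] \leq 1$ \citep{koning2023}.

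Each observation usually offers many $e$-values, which we label by a parameter $\lambda$.

\begin{dfn}[Convex family]\label{dfn:family}
	Let $d \geq 1$, and let $\Lambda \subset \R^d$ be non-empty, compact and convex.
	Statistics $e_i(\lambda) = e_i(\lambda, X_i) \geq 0$ form a \emph{convex family of dimension $d$} if, for every $i$,
	\begin{itemize}
		\item $\lambda \mapsto e_i(\lambda, x)$ is continuous and concave on $\Lambda$ for every $x$,
		\item $\E\, e_i(\lambda) \leq 1$ for every $\lambda \in \Lambda$.
	\end{itemize}
	The family is \emph{affine} if the maps $\lambda \mapsto e_i(\lambda, x)$ are affine.
\end{dfn}

For a pre-specified $\lambda$, the product $L(\lambda) = \prod_{i=1}^n e_i(\lambda)$ is an $e$-value.
Choosing $\lambda$ post-hoc yields at most
\begin{align*}
	M = \max_{\lambda \in \Lambda} L(\lambda).
\end{align*}
A guarantee for $M$ therefore covers every data-dependent choice of $\lambda$.

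\begin{rmk}
	Compactness is only a convenience.
	Our moment bounds extend to any convex $\Lambda$ by monotone convergence along an increasing sequence of compact convex subsets with dense union.
\end{rmk}

\subsection{Examples}
\begin{exm}[Choosing among analyses]
	Each of $n$ independent studies reports $e$-values $E_{i0}, \dots, E_{id}$ from $d+1$ analyses, with arbitrary dependence within a study.
	The averages $e_i(\lambda) = \sum_j \lambda_j E_{ij}$, with $\lambda$ in the probability simplex, form an affine family of dimension $d$.
	Here $M$ is the result of a meta-analysis that picks the most favorable weights in hindsight.
\end{exm}

\begin{exm}[Likelihood ratios in convex models]\label{exm:models}
	Let $X_i$ have a density $f_{i,\lambda}$ that is affine in $\lambda$, and consider the hypothesis $\lambda = \lambda_0$.
	Then $e_i(\lambda) = f_{i,\lambda}(X_i)/f_{i,\lambda_0}(X_i)$ is an affine family, and $M$ is the classical likelihood ratio statistic.
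	This covers multinomial data, the weights of a mixture with known components, and the linear probability model with any fixed design.
\end{exm}

\begin{exm}[Empirical likelihood]\label{exm:moments}
	Consider the hypothesis $\E\, \varphi(X_i) = 0$, for a function $\varphi : \mathcal{X} \to \R^d$ on a given sample space.
	We take
	\begin{align*}
		e_i(\lambda) = 1 + \langle \lambda, \varphi(X_i) \rangle,
		\qquad
		\Lambda = \{\lambda : 1 + \langle \lambda, \varphi(x)\rangle \geq 0 \textnormal{ for all } x \in \mathcal{X}\}.
	\end{align*}
	For inequality constraints $\E\,\varphi(X_i) \leq 0$, we add the restriction $\lambda \geq 0$.
	Under mild conditions, these $e$-values dominate all others for a single observation \citep{clerico2024}.
	The statistic $\log M$ is the dual form of the log empirical likelihood ratio for distributions on $\mathcal{X}$, known as $n\,\mathrm{KL}_{\inf}$ in the bandit literature \citep{honda2010, agrawal2021}.
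\end{exm}

\section{Testing with a post-hoc $e$-value}\label{sec:main}
\subsection{A finite-sample Wilks theorem}
We cannot turn $M$ into an $e$-value by dividing by a constant that is free of $n$.
For multinomial data, $\E M$ grows like $n^{d/2}$ \citep{ordentlich1998}.
Our main result is that this growth disappears at every exponent below 1.

\begin{thm}\label{thm:main}
	For every $n$, every convex family of dimension $d$ and every $0<h<1$,
	\begin{align*}
		\E M^h \leq (1-h)^{-d}.
	\end{align*}
\end{thm}

We may assume that $\Lambda$ has non-empty interior.
Otherwise we work in its affine hull, where the bound is smaller; for a single point it is Jensen's inequality.
For a set of observations $S \subseteq [n] = \{1, \dots, n\}$, we define
\begin{align*}
	W(S) = \int_\Lambda \prod_{i \in S} e_i(\lambda)\, d\lambda.
\end{align*}
The ratio $W(S)/W(S \setminus \{i\})$ is the $e$-value that we obtain from observation $i$ after learning $\lambda$ from the rest of $S$.
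The key fact is that, taken together, these leave-one-out $e$-values are nearly as large as those of any single parameter, whatever the size of $S$.

\begin{lem}[Leave-one-out inequality]\label{lem:loo}
	For all data, every $S \subseteq [n]$ and every $\mu \in \Lambda$,
	\begin{align*}
		\sum_{i \in S} e_i(\mu)\, W(S \setminus \{i\}) \leq (|S| + d)\, W(S).
	\end{align*}
\end{lem}
\begin{proof}
	Let $k = |S|$ and $0<t<1$.
	The map $\lambda \mapsto (1-t)\lambda + t\mu$ sends $\Lambda$ into itself and has Jacobian $(1-t)^d$.
	By non-negativity and concavity,
	\begin{align*}
		W(S)
		&\geq (1-t)^d \int_\Lambda \prod_{i \in S} \big\{(1-t) e_i(\lambda) + t e_i(\mu)\big\}\, d\lambda \\
		&\geq (1-t)^{d+k}\, W(S) + t(1-t)^{d+k-1} \sum_{i \in S} e_i(\mu)\, W(S \setminus \{i\}),
	\end{align*}
	where we expand the product and drop the terms with two or more factors $te_i(\mu)$.
	Now subtract $(1-t)^{d+k}W(S)$, divide by $t$ and let $t \to 0$.
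\end{proof}

We use this to dominate $M^h$, for all data, by a multiple of an $e$-value.

\begin{proof}[Proof of Theorem \ref{thm:main}]
	Let $S_s$ be a random set that contains each $i \in [n]$ independently with probability $s$.
	We write $\E_S$ for the expectation over this set, with the data held fixed.

	Fix data with $M>0$, and let $\mu$ attain the maximum.
	Every $e_i$ is then positive at $\mu$, and by concavity also on the interior of $\Lambda$.
	Hence $W(S)>0$ for every $S$.
	Lemma \ref{lem:loo} and $\log x \leq x-1$ give
	\begin{align}\label{eq:logloo}
		\sum_{i \in S} \log \frac{W(S)}{W(S \setminus \{i\})} \geq \sum_{i \in S} \log e_i(\mu) - d.
	\end{align}
	The function $w(s) = \E_S \log W(S_s)$ is a polynomial in $s$.
	Differentiating in the inclusion probability of each $i$ in turn,
	\begin{align*}
		w'(s)
		= \sum_{i=1}^n \E_S \log \frac{W(S_s \cup \{i\})}{W(S_s \setminus \{i\})}
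		= \frac{1}{s}\, \E_S \sum_{i \in S_s} \log \frac{W(S_s)}{W(S_s \setminus \{i\})},
	\end{align*}
	because the $i$-th ratio in the middle is independent of the event $i \in S_s$.
	By \eqref{eq:logloo}, we find $w'(s) \geq \log M - d/s$.
	Integrating over $s \in [1-h, 1]$ yields
	\begin{align*}
		\E_S \log \frac{W([n])}{W(S_{1-h})} = w(1) - w(1-h) \geq h \log M + d \log(1-h).
	\end{align*}
	Jensen's inequality now gives
	\begin{align}\label{eq:pathwise}
		(1-h)^d M^h \leq \E_S\, \frac{W([n])}{W(S_{1-h})}.
	\end{align}
	This also holds if $M=0$, where we set a ratio with denominator zero equal to zero.

	It remains to take the expectation over the data.
	For a fixed $S$, independence and Tonelli's theorem give
	\begin{align*}
		\E\big[W([n]) \mid (X_i)_{i \in S}\big]
		= \int_\Lambda \prod_{i \in S} e_i(\lambda) \prod_{i \notin S} \E\, e_i(\lambda)\, d\lambda
		\leq W(S).
	\end{align*}
	So $W([n])/W(S)$ is an $e$-value for every $S$, and so is the average in \eqref{eq:pathwise}.
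\end{proof}

\subsection{Post-hoc $p$-values and critical values}
\citet{koning2023} calls a statistic $e \geq 0$ $h$-valid if $\E\, e^h \leq 1$, for $h>0$, and geometric if $\E \log e \leq 0$.
Theorem \ref{thm:main} says that $(1-h)^{d/h}M$ is $h$-valid.
Since $\E \log M \leq h^{-1}\log \E M^h$, letting $h \to 0$ shows that $\exp(-d)M$ is geometric.
We also obtain post-hoc $p$-values that depend on the data only through $M$.

\begin{cor}[Post-hoc level and analysis]\label{cor:p}
	For every $0<h<1$, $(1-h)^{-d}M^{-h}$ is a post-hoc $p$-value.
	So is
	\begin{align*}
		p = \left(\int_0^1 (1-h)^d M^h\, dh\right)^{-1},
	\end{align*}
	which satisfies $p \leq 2(\log M)^{d+1}/(d!\, M)$ whenever $\log M \geq d+1$.
\end{cor}
\begin{proof}
	Validity follows from Theorem \ref{thm:main} and Tonelli's theorem.
	With $x = \log M$, the integral equals $M x^{-d-1}\int_0^x s^d \exp(-s)\,ds$.
	The last integral is at least $d!/2$ for $x \geq d+1$, since the median of a gamma distribution is below its mean.
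\end{proof}

For a pre-specified level, we use the critical value
\begin{align*}
	\kappa_d(t) = d + \sqrt{2dt} + t.
\end{align*}

\begin{cor}[Likelihood ratio test]\label{cor:tail}
	For every $0<\alpha<1$, we have $\Prob\{\log M \geq \kappa_d(\log(1/\alpha))\} \leq \alpha$.
\end{cor}
\begin{proof}
	For $t>0$, let $s = \sqrt{2t/d}$ and $h = s/(1+s)$.
	The inequality $\log(1+s) \leq s - s^2/(2+2s)$ rearranges to
	\begin{align}\label{eq:chernoff}
		(1-h)^{-d}\exp\{-h\,\kappa_d(t)\} \leq \exp(-t).
	\end{align}
	Now apply Markov's inequality to $M^h$, with $t = \log(1/\alpha)$.
\end{proof}

Inverting this test gives finite-sample confidence regions in Examples \ref{exm:models} and \ref{exm:moments}.

\subsection{Examples}
\begin{exm}[Size of the improvement]
	Take the weights of a mixture with $d=10$, $n=10^4$ and $\alpha = .05$.
	Wilks's approximation compares $\log M$ to $9.2$, with no guarantee.
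	The minimax regret of \citet{ordentlich1998}, combined with Markov's inequality, gives a valid critical value of about $42$, which grows with $n$.
	Corollary \ref{cor:tail} gives $20.8$ for every $n$.
\end{exm}

\begin{exm}[The degrees of freedom must be inflated]
	Let $n=d$, $\Lambda = [-1,1]^d$ and $e_i(\lambda) = 1 + \lambda_i X_i$, where the $X_i$ are fair random signs.
	Then $M = 2^d$, so that $\E \log M > .69\, d$.
	The bound $\E \log M \leq d$ is therefore within a factor $1.45$ of the worst case, and it cannot be replaced by the asymptotic value $d/2$.
\end{exm}

\begin{exm}[Independence is needed]\label{exm:lil}
	With fair signs and $e_i(\lambda) = 1 + \lambda X_i$, $|\lambda| \leq 1$, the maximum $M_n$ after $n$ observations satisfies $\log M_n \geq (X_1 + \dots + X_n)^2/(2n)$ by Pinsker's inequality.
	The law of the iterated logarithm gives $\limsup_n \log M_n/\log\log n \geq 1$ almost surely.
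	Suppose we set $e_i \equiv 1$ once $M_n$ has passed a given threshold.
	Then every $e_i(\lambda)$ still has mean 1 given the past, while the threshold is passed with probability tending to 1.
	So no bound that is free of $n$ holds for sequentially valid $e$-values.
\end{exm}

\section{The exact price of a post-hoc choice}\label{sec:price}
Strong evidence is governed by exponents $h$ close to 1.
In this regime, the doubling of the degrees of freedom is unnecessary: up to a constant, no affine family at any sample size does worse than the Wilks limit.

\begin{thm}\label{thm:sharp}
	For every $d$ there is a finite constant $C_d$ such that, for all $0<h<1$,
	\begin{align*}
		(1-h)^{-d/2} \leq \sup \E M^h \leq C_d\, (1-h)^{-d/2},
	\end{align*}
	where the supremum is over all $n$ and all affine families of dimension $d$.
\end{thm}

For the lower bound, take a multinomial model with $d+1$ equally likely categories.
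By Wilks's theorem, $\log M$ converges in distribution to a gamma variable with shape $d/2$ and scale 1, and we apply Fatou's lemma.
The upper bound is proved in Appendix \ref{proof:sharp}.

This characterizes the corrections that turn $1/M$ into a post-hoc $p$-value.

\begin{cor}[Integral test]\label{cor:test}
	Let $g : [1, \infty) \to (0, \infty)$ be non-increasing, and define
	\begin{align*}
		p = \frac{C\, (\log M)^{d/2}}{M\, g(\log M)} \quad \textnormal{if } \log M \geq 1,
		\qquad p = \infty \quad \textnormal{otherwise}.
	\end{align*}
	There is a constant $C$ for which $p$ is a post-hoc $p$-value for all $n$ and all affine families of dimension $d$ if and only if $\int_1^\infty g(x)\, dx/x < \infty$.
\end{cor}
\begin{proof}
	On the event $2^k \leq \log M < 2^{k+1}$, we have $M \leq \exp(1) M^h$ for $h = 1 - 2^{-k-1}$.
	By Theorem \ref{thm:sharp}, this event contributes at most $\exp(1)\, 2^{d/2} C_d\, g(2^k)$ to $\E[C/p]$.
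	The sum over $k \geq 0$ is finite if the integral is.

	Conversely, in the multinomial model above, Fatou's lemma gives
	\begin{align*}
		\liminf_{n \to \infty} \E[C/p] \geq \frac{1}{\Gamma(d/2)} \int_1^\infty \frac{g(x)}{x}\, dx,
	\end{align*}
	since $g$ is continuous almost everywhere.
\end{proof}

For example, we may take $g(x) = (1+\log x)^{-2}$, but not $g = 1$.
On the logarithmic scale, choosing both the level and the analysis post-hoc thus costs $(d/2 + o(1))\log\log M$.
The usual penalty $(d/2)\log n$ has the same form, with the sample size in place of the evidence $\log M$.

\begin{rmk}
	Theorems \ref{thm:main} and \ref{thm:sharp} complement each other.
	The first has explicit constants and is of the right order in $d$.
	The second has the right exponent, but our $C_d$ grows faster than exponentially in $d$.
	We do not know whether $C_d$ may be replaced by $C^d$ for a universal $C$.
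\end{rmk}

\section{Beyond a single test}\label{sec:beyond}
\subsection{Sequential testing}
Example \ref{exm:lil} shows that monitoring $M_n$ as the data arrive must cost at least $\log\log n$.
For i.i.d.\ data, this is all it costs.
We combine Theorem \ref{thm:main} with the reverse martingale technique of \citet{manole2023}.
We write $\zeta(\eta) = \sum_{k \geq 1} k^{-\eta}$.

\begin{cor}[Anytime validity]\label{cor:anytime}
	Let $X_1, X_2, \dots$ be i.i.d., and let $e_i(\lambda) = e(\lambda, X_i)$ be a convex family of dimension $d$.
	For $\eta>1$ and $0<\alpha<1$, put $t_n = \log(\zeta(\eta)/\alpha) + \eta \log(1 + \log_\eta n)$.
	Then
	\begin{align*}
		\Prob\{\log M_n \geq \eta\, \kappa_d(t_n) \textnormal{ for some } n \geq 1\} \leq \alpha.
	\end{align*}
\end{cor}
\begin{proof}
	Fix $N$ and $h$, and let $U_n = M_n^{hN/n}$ for $n \geq N$.
	Let $M_n^{(i)}$ and $U_n^{(i)}$ be computed from the first $n+1$ observations with the $i$-th left out.
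	Each observation appears in $n$ of these samples, so that $M_{n+1}^n \leq \prod_{i=1}^{n+1} M_n^{(i)}$.
	The inequality of arithmetic and geometric means gives
	\begin{align*}
		U_{n+1} \leq \frac{1}{n+1}\sum_{i=1}^{n+1} U_n^{(i)} = \E[U_n \mid \mathcal{G}_{n+1}],
	\end{align*}
	where $\mathcal{G}_n$ is generated by the unordered first $n$ observations and by all later observations.
	So $(U_n)_{n \geq N}$ is a non-negative reverse submartingale.
	By Doob's maximal inequality, Theorem \ref{thm:main} and \eqref{eq:chernoff},
	\begin{align*}
		\Prob\{(N/n) \log M_n \geq \kappa_d(t) \textnormal{ for some } n \geq N\} \leq \exp(-t).
	\end{align*}
	We apply this with $N = \lceil \eta^k \rceil$ and $t = \log(\zeta(\eta)/\alpha) + \eta\log(k+1)$, for $k = 0, 1, \dots$.
	These probabilities sum to at most $\alpha$.
	For $k = \lfloor \log_\eta n \rfloor$ we have $N \leq n < \eta N$ and $t \leq t_n$, which gives the claim.
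\end{proof}

The boundary is asymptotic to $\eta^2 \log\log n$, so its leading constant is arbitrarily close to optimal in every dimension.
Boundaries of this order are known for a bounded scalar mean \citep{orabona2024}.
For several moment constraints, the boundaries that we know grow with $\log n$ \citep{agrawal2021}.

\subsection{Maximum likelihood estimation}
Theorem \ref{thm:main} also controls where the maximum is attained.
Let $\mathsf{H}^2(f, f') = \frac{1}{2}\int (\sqrt{f} - \sqrt{f'})^2$ denote the squared Hellinger distance.

\begin{cor}[Risk of maximum likelihood]\label{cor:mle}
	Let the densities $f_\lambda$ be affine in $\lambda \in \Lambda \subset \R^d$, with $\Lambda$ compact and convex.
	Let $X_1, \dots, X_n$ be i.i.d.\ with density $f_{\lambda_0}$, $\lambda_0 \in \Lambda$.
	With probability at least $1-\alpha$, every maximum likelihood estimator $\widehat{\lambda}$ satisfies
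	\begin{align*}
		\mathsf{H}^2(f_{\widehat{\lambda}}, f_{\lambda_0}) \leq 48\, \frac{d \log 10 + \log(1/\alpha)}{n}.
	\end{align*}
\end{cor}

The proof is in Appendix \ref{proof:mle}.
The rate $d/n$ cannot be improved, already for multinomial data.
The assumption-free bound for maximum likelihood in convex models that follows from \citet{baraud2018} has an extra logarithmic factor.
For mixtures, \citet{compton2026} bound the local Hellinger entropy by $O(d)$ and attain optimal rates with estimators built from coverings.

\appendix
\section{Proofs}
\subsection{Proof of Theorem \ref{thm:sharp}}\label{proof:sharp}
We cover $\Lambda$ by convex sets on which the likelihood ratio is nearly constant, and count how many we need.
The constants $C_d \geq 1$ and $c_d>0$ depend only on $d$ and may change between lines.

We replace $e_i(\lambda)$ by $f_i(\lambda) = e_i(\lambda) + 1 - \E\, e_i(\lambda)$.
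This is affine, has mean exactly 1, and can only increase $M$.
We view $f_1(\lambda), \dots, f_n(\lambda)$ as one function $f(\lambda)$ on the disjoint union of the $n$ sample spaces.
Let $\nu$ be the measure on this union that equals the distribution of $X_i$ on the $i$-th part, and define
\begin{align*}
	\rho(\lambda, \lambda')^2 = \int \big(\sqrt{f(\lambda)} - \sqrt{f(\lambda')}\big)^2 d\nu,
	\qquad
	H(\lambda)^2 = \int \big(\sqrt{f(\lambda)} - 1\big)^2 d\nu.
\end{align*}
Then $\rho$ is a continuous pseudometric, and $|H(\lambda) - H(\lambda')| \leq \rho(\lambda, \lambda')$.
Both $H^2$ and $\rho(\cdot, \lambda')^2$ are convex.

\medskip
\noindent\textbf{A normal form}.
Let $K \subseteq \Lambda$ be compact and convex, with $\rho$-diameter at most $R$.
We assume that $K$ has dimension $d$.
Otherwise the arguments below apply in its affine hull, and they are trivial for a single point.
By John's theorem, we may change coordinates affinely so that $\mathbb{B} \subseteq K \subseteq d\,\mathbb{B}$, where $\mathbb{B}$ is the unit ball.
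Since $f$ is affine and non-negative on $\mathbb{B}$, we may write
\begin{align}\label{eq:normal}
	f(\lambda) = f(0)\, g_\lambda, \qquad g_\lambda = 1 + \langle \lambda, y \rangle, \qquad |y| \leq 1,
\end{align}
with $y=0$ where $f(0)=0$.
Let $d\nu_0 = f(0)\, d\nu$.
For a unit vector $v$, we have $|\langle v, y\rangle| \leq (1+\sqrt{2})\,|\sqrt{g_v} - 1|$, so that $\int \langle v, y\rangle^2 d\nu_0 \leq 6R^2$.
Summing over a basis,
\begin{align}\label{eq:variance}
	\int |y|^2\, d\nu_0 \leq 6dR^2.
\end{align}

\begin{lem}[Covering]\label{lem:cover}
	If $K \subseteq \Lambda$ is compact and convex with $\rho$-diameter at most $R$, where $R \geq 1$, then $K$ is a union of at most $C_d R^d$ compact convex sets of $\rho$-diameter at most $12$.
\end{lem}
\begin{proof}
	We use the normal form.
	Let $\delta(\lambda) \in [0,d]$ be the Euclidean distance from $\lambda \in K$ to the boundary of $K$, which is a concave function.
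	For an interior point $a$, let $\ell(a) = 1 + \log(d/\delta(a)) \geq 1$.

	\emph{Step 1: a divergence.}
	Since $g$ is non-negative on $K$, we have $\delta(a)|y| \leq g_a \leq d+1$.
	If $|y| \leq 1/(2d)$, then $|\log g_a| \leq 2d|y|$.
	Otherwise, $g_a \geq \delta(a)/(2d)$.
	In both cases, $|\log g_a| \leq C_d\, |y|\, \ell(a)$.
	Define
	\begin{align*}
		\Phi(\lambda) = \int (g_\lambda \log g_\lambda - g_\lambda + 1)\, d\nu_0,
		\qquad
		G(a) = \int y \log g_a\, d\nu_0.
	\end{align*}
	The function $\Phi$ is convex and continuous on $K$.
	By \eqref{eq:variance} and $0 \leq s\log s - s + 1 \leq (s-1)^2$,
	\begin{align}\label{eq:gradient}
		0 \leq \Phi \leq C_d R^2, \qquad |G(a)| \leq C_d R^2 \ell(a).
	\end{align}
	Consider
	\begin{align*}
		D(\lambda, a) = \Phi(\lambda) - \Phi(a) - \langle G(a), \lambda - a\rangle
		= \int \Big(g_\lambda \log\frac{g_\lambda}{g_a} - g_\lambda + g_a\Big)\, d\nu_0.
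	\end{align*}
	The inequality $s\log(s/t) - s + t \geq (\sqrt{s} - \sqrt{t})^2$ and \eqref{eq:gradient} give
	\begin{align}\label{eq:divergence}
		\rho(\lambda, a)^2 \leq D(\lambda, a) \leq C_d R^2 \ell(a), \quad \textnormal{for all } \lambda \in K.
	\end{align}

	\emph{Step 2: disjoint sets.}
	Let $\lambda_1, \dots, \lambda_N$ be a maximal subset of $K$ with pairwise $\rho$-distances larger than $6$.
	It is finite by compactness.
	The $\rho$-balls of radius $6$ in $K$ around these points are compact and convex and cover $K$, so it suffices to bound $N$.

	Let $a_j$ maximize $\delta$ over the $\rho$-ball of radius $2$ in $K$ around $\lambda_j$.
	By continuity, this ball contains interior points of $K$, so that $\delta(a_j)>0$.
	Define the compact convex sets
	\begin{align*}
		A_j = \{\lambda \in K : D(\lambda, a_j) \leq 1\}.
	\end{align*}
	By \eqref{eq:divergence}, every $\lambda \in A_j$ has $\rho(\lambda, \lambda_j) \leq 3$, so the $A_j$ are disjoint.
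	Moreover, $\lambda_j + \frac{4}{9}(\lambda - \lambda_j)$ lies in the ball of radius $2$, by convexity of $\rho^2$.
	Concavity of $\delta$ and the choice of $a_j$ then give
	\begin{align}\label{eq:depth}
		\delta(\lambda) \leq \tfrac{9}{4}\,\delta(a_j), \quad \textnormal{for all } \lambda \in A_j.
	\end{align}
	By \eqref{eq:divergence} and convexity, $A_j$ contains $a_j + t_j(K - a_j)$, where $t_j = 1/(C_d R^2 \ell(a_j))$.
	In particular, $A_j - A_j \supseteq 2t_j \mathbb{B}$.

	\emph{Step 3: disjoint polar sets.}
	Let
	\begin{align*}
		B_j = G(a_j) + \tfrac{1}{2}(A_j - A_j)^\circ,
	\end{align*}
	where $A^\circ = \{w : \langle w, v\rangle \leq 1 \textnormal{ for all } v \in A\}$.
	Take $z = G(a_j) + w \in B_j$, and let $\lambda$ maximize $\langle z, \cdot\rangle - \Phi$ over $K$.
	Then $\lambda$ also maximizes the concave function $\langle w, \cdot - a_j\rangle - D(\cdot, a_j)$, which vanishes at $a_j$.
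	This function is therefore non-negative on the segment from $a_j$ to $\lambda$.
	If $\lambda \notin A_j$, the segment contains a point $\lambda'$ with $D(\lambda', a_j) = 1$, and we get $1 \leq \langle w, \lambda' - a_j\rangle \leq 1/2$.
	Hence $\lambda \in A_j$.
	As the $A_j$ are disjoint, so are the $B_j$.

	By Step 2 and \eqref{eq:gradient}, we have $B_j \subseteq C_d R^2 \ell(a_j)\, \mathbb{B}$.
	By John's theorem, there is a centered ellipsoid $\mathcal{E}$ with a translate inside $A_j$ and with $A_j - A_j \subseteq 2d\,\mathcal{E}$.
	Since $\vol(\mathcal{E})\vol(\mathcal{E}^\circ) = \vol(\mathbb{B})^2$, this gives $\vol(A_j)\vol(B_j) \geq c_d$.

	\emph{Step 4: counting.}
	For $k \geq 1$, let $J_k = \{j : k \leq \ell(a_j) < k+1\}$.
	For $0<t<1$, every point of $(1-t)K$ has $\delta \geq t$.
	So $\vol\{\lambda \in K : \delta(\lambda) < t\} \leq C_d\, t$ for all $t>0$.
	By \eqref{eq:depth} and disjointness,
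	\begin{align*}
		\sum_{j \in J_k} \vol(A_j) \leq C_d \exp(-k), \qquad \sum_{j \in J_k} \vol(B_j) \leq C_d\, (R^2 k)^d.
	\end{align*}
	The Cauchy--Schwarz inequality yields
	\begin{align*}
		\sqrt{c_d}\; |J_k| \leq \sum_{j \in J_k} \sqrt{\vol(A_j)\vol(B_j)} \leq C_d\, R^d\, k^{d/2}\exp(-k/2).
	\end{align*}
	Summing over $k$ gives $N \leq C_d R^d$.
\end{proof}

\begin{lem}[A single set]\label{lem:local}
	Let $K \subseteq \Lambda$ be non-empty, compact and convex, with $\rho$-diameter at most $12$.
	Then there is a point $c \in K$ such that, for $1/2 \leq h < 1$,
	\begin{align*}
		\E \max_{\lambda \in K} L(\lambda)^h \leq C_d \exp\{-(1-h)H(c)^2/3\}.
	\end{align*}
\end{lem}
\begin{proof}
	Let $c$ be the origin of the normal form \eqref{eq:normal}, and let $y_i$ be the value of $y$ at observation $i$.
	As $1+s \leq \exp(s)$, we have $\max_K L \leq L(c) Z$, where $Z = \exp(d\,|\sum_i y_i|)$.

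	Let $d\mathbb{Q} = L(c)\, d\Prob$, which is a product probability measure.
	Under $\mathbb{Q}$ the $y_i$ are independent.
	They have mean zero, because $\E f_i(\lambda) = 1$ on $\mathbb{B}$.
	Further, $|y_i| \leq 1$, and $\sum_i \E^{\mathbb{Q}}|y_i|^2 \leq C_d$ by \eqref{eq:variance}.
	We bound $Z^2$ by the sum of $\exp(\pm 2d^{3/2}\sum_i y_{ik})$ over both signs and all coordinates $k$.
	Using $\exp(s) \leq 1 + s + s^2\exp(|s|)$ for each factor, we obtain
	\begin{align*}
		\E[L(c)Z^2] = \E^{\mathbb{Q}} Z^2 \leq C_d.
	\end{align*}
	With $r = h/(2-h)$, H\"older's inequality gives
	\begin{align*}
		\E[(L(c)Z)^h] \leq \big(\E[L(c)Z^2]\big)^{h/2}\, \big(\E\, L(c)^r\big)^{1-h/2}.
	\end{align*}
	For $s \geq 0$, the weighted inequality of arithmetic and geometric means gives
	\begin{align*}
		s^r \leq rs + 1 - r - \min(r, 1-r)\,(\sqrt{s} - 1)^2.
	\end{align*}
	Indeed, the right-hand side is an average of $1$ and $\sqrt{s}$ if $r \leq 1/2$, and of $\sqrt{s}$ and $s$ otherwise.
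	Since $\min(r, 1-r) \geq \frac{2}{3}(1-h)$ and $\E f_i(c) = 1$, it follows that $\E\, L(c)^r \leq \exp\{-\frac{2}{3}(1-h)H(c)^2\}$.
	Finally, $1 - h/2 \geq 1/2$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:sharp}]
	For $h<1/2$, Theorem \ref{thm:main} gives $\E M^h \leq 2^d$.
	So let $\varepsilon = 1-h \leq 1/2$, and consider the compact convex sets
	\begin{align*}
		K_k = \{\lambda \in \Lambda : H(\lambda) \leq 2^k/\sqrt{\varepsilon}\}, \quad k = 0, 1, \dots.
	\end{align*}
	Their union is $\Lambda$, and $K_k$ has $\rho$-diameter at most $2^{k+1}/\sqrt{\varepsilon}$.
	By Lemma \ref{lem:cover}, $K_k$ is a union of at most $C_d\, 2^{kd}\varepsilon^{-d/2}$ compact convex sets of diameter at most $12$.

	For $k \geq 1$, we keep only the sets that are not contained in $K_{k-1}$.
	The remaining sets still cover $\Lambda$.
	Every point $c$ of such a set has $H(c) \geq 2^{k-1}/\sqrt{\varepsilon} - 12$, and hence $\varepsilon H(c)^2 \geq 4^{k-1}/2 - 144$.
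	Bounding the maximum over the sets by a sum and applying Lemma \ref{lem:local},
	\begin{align*}
		\E M^h \leq C_d\, \varepsilon^{-d/2}\Big(1 + \sum_{k \geq 1} 2^{kd}\exp(-4^{k-1}/6)\Big) \leq C_d\, \varepsilon^{-d/2}.
	\end{align*}
\end{proof}

\subsection{Proof of Corollary \ref{cor:mle}}\label{proof:mle}
\begin{proof}
	We pass to the affine hull of the set of densities, whose dimension is at most $d$.
	We may thus assume that $\lambda_0 = 0$ and $f_\lambda = f_0 + u_\lambda$, where $\lambda \mapsto u_\lambda$ is an injective linear map from $\R^d$ to the integrable functions.
	Define
	\begin{align*}
		\Theta(\lambda) = \frac{1}{2}\int \big(\sqrt{f_0 + |u_\lambda|} - \sqrt{f_0}\big)^2, \quad \lambda \in \R^d.
	\end{align*}
	This function is finite, even, convex and positive away from zero.
	By concavity of the square root, $\Theta(2\lambda) \leq 4\Theta(\lambda)$.
	For $0 < s \leq f$, the ratio of $\sqrt{f} - \sqrt{f-s}$ to $\sqrt{f+s} - \sqrt{f}$ lies in $[1, 1+\sqrt{2}]$.
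	Hence,
	\begin{align}\label{eq:theta}
		\Theta(\lambda) \leq \mathsf{H}^2(f_\lambda, f_0) \leq 6\,\Theta(\lambda), \quad \textnormal{for } \lambda \in \Lambda.
	\end{align}

	Let $r = 2(d\log 10 + \log(1/\alpha))/n$.
	We may assume $r<1$, as $\mathsf{H}^2 \leq 1$.
	Let $\|\cdot\|$ be the norm with unit ball $\{\Theta \leq r\}$.
	Choose a $1/2$-net $\mathcal{W}$ of the dual unit sphere with at most $5^d$ elements, so that $\max_{w \in \mathcal{W}}\langle w, \lambda\rangle \geq \|\lambda\|/2$.
	If $\mathsf{H}^2(f_\lambda, f_0) > 24r$, then $\Theta(\lambda) > 4r$ by \eqref{eq:theta}, and so $\|\lambda\| > 2$.
	Such a $\lambda$ belongs to one of the compact convex sets
	\begin{align*}
		\Lambda_w = \{\lambda \in \Lambda : \langle w, \lambda\rangle \geq 1\}, \quad w \in \mathcal{W}.
	\end{align*}
	On $\Lambda_w$ we have $\|\lambda\| \geq 1$, and hence $\mathsf{H}^2(f_\lambda, f_0) \geq \Theta(\lambda) \geq r$.
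	So, if $\Lambda_w$ is non-empty,
	\begin{align*}
		e_i(\lambda) = \frac{\sqrt{f_\lambda(X_i)/f_0(X_i)}}{1-r}, \quad \lambda \in \Lambda_w,
	\end{align*}
	is a convex family.
	If a maximum likelihood estimator lies in $\Lambda_w$, then the maximum $M$ of this family is at least $(1-r)^{-n}$.
	By Theorem \ref{thm:main} with $h=1/2$ and Markov's inequality, this has probability at most $2^d(1-r)^{n/2}$.
	A union bound over $\mathcal{W}$ gives a total probability of at most $10^d\exp(-nr/2) = \alpha$.
\end{proof}

\end{document}
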